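# The contact process on Poisson Brownian motions has a sharp phase transition

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the SIS infection carried by a Poisson system of independent Brownian motions in $\mathbb R^d$, $d\ge1$. At every density below the critical one, the lifetime and range of the infection have stretched exponential tails. Above the critical density, survival almost surely implies local survival and spreading at positive speed. For instantaneous transmission, this second result assumes a finite recovery rate and a density below the static percolation threshold. The critical density is finite and continuous in the rates. The subcritical theorem also holds for the lattice model of Kesten and Sidoravicius.

## 1. Introduction

### The model

Fix $d\ge1$ and $r>0$. Particles start from a Poisson process of intensity $\eta$ on $\mathbb R^d$ and perform independent standard Brownian motions. Two particles are *in contact* when their distance is at most $2r$. Each particle carries Poisson recovery marks of rate $\mu$. We consider the two models of Gracar [G].

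* **Finite-rate model**, $\lambda,\mu\in(0,\infty)$. Each ordered pair carries Poisson marks of rate $\lambda$. A mark is a transmission if the pair is in contact. Every recovery mark is effective.
* **Instantaneous model**, $\lambda=\infty$, $\mu\in(0,\infty]$. Every instant of contact is a transmission. A recovery mark is effective only if its particle is in contact with no other. For $\mu=\infty$, every instant is a recovery mark.

An *open path* consists of particles $u_0,\dots,u_k$ and times $t_0<\dots<t_{k+1}$ such that $u_{j-1}$ transmits to $u_j$ at time $t_j$, and $u_j$ has no effective recovery mark in $(t_j,t_{j+1}]$. Its *trace* is the position of the current carrier as a function of time. The infected set $I_t$ consists of the endpoints at time $t$ of open paths from $I_0$. Let $\operatorname{rad}(I_t)$ be the largest distance of an infected particle from the origin.

Write $P_\eta$ for the law of the Poisson system, and $P^0_\eta$ for the law with one infected particle added at the origin. Put
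$$\theta(\eta)=P_\eta^0(I_t\ne\emptyset\text{ for all }t),\qquad \eta_c=\eta_c(\lambda,\mu)=\inf\{\eta:\theta(\eta)>0\}.$$
Let $\eta_B$ be the percolation threshold of the static contact graph; it is infinite for $d=1$. Set $\bar\eta=\infty$ in the finite-rate model and $\bar\eta=\eta_B$ in the instantaneous model.

### Previous results

Kesten and Sidoravicius [KS] proved that an infection with recovery among Poisson random walks on $\mathbb Z^d$ has a phase transition. They left open local survival and the location of the surviving infection, noting that a special argument gives local survival for $d=1$. Gracar and Stauffer [GS] and Baldasso and Stauffer [BS] obtained positive speed and local survival in perturbative regimes, such as slow recovery. Baldasso, Hilário and Ornelas [BHO] proved extinction at small density and survival at large density for zero-range particles.

For the present models, Gracar [G] proved that $0<\eta_c\le\bar\eta$ and $\eta_c(\infty,\mu)<\infty$. For $d\ge2$ and small enough $\mu$, he proved survival at positive speed. The SIR variant is a different model; see for instance arXiv:2612.10581.

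These results leave room for intermediate phases, with slow extinction or with survival but no linear growth. For Bernoulli percolation and the classical contact process, such phases are excluded by [Me, AB, BG1, BG2]. Sharpness is also known for some strongly correlated models: Gaussian level sets [DGRS, Mu1] and the ballisticity of a walk on the exclusion process [CKR]. To my knowledge it was not known for any SIS infection in a conserved moving population.

### New results

**Theorem 1 (subcritical phase).** In both models, for every $\eta<\eta_c$ there are $c,C>0$ such that
$$P^0_\eta(I_t\neq\emptyset)+P^0_\eta\Big(\sup_s\operatorname{rad}(I_s)\ge t\Big)\le Ce^{-t^c}\qquad(t\ge1).\tag{1.1}$$
If $\eta_c<\bar\eta$, then $\theta(\eta)\ge c(\eta-\eta_c)^{217d}$ for $\eta$ slightly above $\eta_c$. The bound (1.1) also holds at every subcritical density in the lattice models of [KS] and [BS].

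**Theorem 2 (supercritical phase).** Let $\mu<\infty$ and $\eta_c<\eta<\bar\eta$. There is $v>0$ such that, $P_\eta^0$-almost surely on survival, $\liminf_{t\to\infty}\operatorname{rad}(I_t)/t\ge v$ and every ball contains infected particles at arbitrarily large times.

**Theorem 3 (the critical density).**

(a) In the finite-rate model, $\eta_c(\lambda,\mu)$ is finite and continuous on $(0,\infty)^2$. For each $\mu$ it tends to $\infty$ as $\lambda\downarrow0$.

(b) The function $\mu\mapsto\eta_c(\infty,\mu)$ is continuous on $(0,\infty]$. In particular, $\sup_{\mu<\infty}\eta_c(\infty,\mu)=\eta_c(\infty,\infty)$.

For the finite-rate model these theorems cover every non-critical parameter in every dimension. They solve Problems 4 and 5 of [G], the continuity questions in Problem 2, and the local survival question below $\eta_B$ in Problem 3.

I do not treat the critical point, and the exponents are not optimal. I also do not settle Problem 1 of [G], which asks whether $\eta_c(\infty,\mu)<\eta_B$ for every $\mu$. For the instantaneous model, [G] shows that the range in Theorem 2 is non-empty when $d=1$ or $\mu$ is small.

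### The main idea

A particle can influence the infection at arbitrarily distant times. Moreover, the pivotal configurations might be exactly those with an abnormal local density. These are the two obstacles to the usual differential inequalities.

If the survival probability has a small derivative in $\eta$, then the survival indicator is close to a Poisson chaos of low order. We show that a low-order chaos cannot concentrate on configurations in which the future of a given particle matters. On all other configurations, a supermartingale estimate applies. This replaces hypercontractivity in the familiar low-degree/high-degree splitting of [KKL].

Theorem 2 follows the steering scheme of [BG1]. Its additional ingredients are a Galilean tilt and a restart lemma for the conserved medium.

## 2. Preliminaries

Write $B_L=[-L,L]^d$ and $S_L=\{x:|x_1|\le L\}$. Diameters and lattice distances use the sup norm. Let $\mathcal F_t$ be generated by all trajectories and marks up to time $t$, and let $p_s$ be the heat kernel.

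An *open trace* is the restriction of the trace of an open path to a closed time interval. Its jumps are at most $2r$, and its openness depends only on particles within $6r$ of it. Adding particles destroys no open path. An event or function is *increasing* if adding particles, with their marks, cannot decrease it.

We use the Mecke equation, the Harris and Poincaré inequalities, Russo's formula and the chaos expansion for Poisson processes; see [LP].

Let $A_T$ be the event that an open path from $B_1$ at time $0$ reaches time $T$, and put $\theta_T(\eta)=P_\eta(A_T)$. By Mecke and Cauchy–Schwarz,
$$\theta_T(\eta)\le2^d\eta\,P_\eta^0(I_T\ne\emptyset)\le C\sqrt{\theta_T(\eta)}.\tag{2.1}$$

**Lemma 1 (speed).** Fix $\eta_1<\bar\eta$. For $\eta\le\eta_1$, the probability that an open trace within $[0,1]$ starts in $B_1$ and has diameter at least $k$ is at most $Ce^{-k^c}$. The constants are uniform in $\mu\ge0$ and, in the finite-rate model, in bounded $\lambda$.

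*Proof.* Take $k$ large and stop the trace when its diameter reaches $k$.

In the instantaneous model, scaling gives $r'>r$ such that the static graph with range $2r'$ is subcritical at $\eta_1$. Its cluster sizes have exponential tails [P, Chapter 10]. Cut $[0,1]$ into $\lceil k^{1/3}\rceil$ equal intervals. Outside an event of probability $Ce^{-ck^{1/3}}$, every particle visiting $B_{3k}$ moves less than $r'-r$ in each interval, and at the start of each interval every $2r'$-cluster meeting $B_{3k}$ has diameter at most $k^{1/3}$. The trace then has diameter at most $Ck^{2/3}<k$.

In the finite-rate model, put $a=1/(d+3)$. Outside an event of probability $Ce^{-ck^a}$, every particle visiting $B_{3k}$ moves less than $k^a$, and every unit lattice cube in $B_{4k}$ initially holds at most $k^a$ particles. Each of these particles then meets at most $Ck^{a(d+1)}$ of the others. After loop erasure, the trace yields $j=\lceil ck^{1-a}\rceil$ successive transmissions along distinct particles. Given the trajectories, the expected number of such chains is at most $Ck^{d+1}(C\lambda k^{a(d+1)})^j/j!$. This suffices, since $a(d+1)<1-a$. ∎

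Let $\zeta$ be a Poisson process of intensity $b$, let $p$ be a bounded probability density, and put $Z=b^{-1}\sum_{y\in\zeta}p(y)$. For bounded $U$, the Mecke equation gives
$$\int p(y)\,E[U(\zeta+y)-U(\zeta)]\,dy=E[U(\zeta)(Z-1)].\tag{2.2}$$
Here $EZ=1$. The summands of $Z$ and its variance are at most $\|p\|_\infty/b$.

The error in the next lemma does not depend on the spatial supports of the functions, unlike the errors in [BHO, G]. Muirhead [Mu2] proved an inequality with this feature for Gaussian processes.

**Lemma 2 (decoupling).** Let $\eta\ge\eta_0>0$, $s\ge s_0(\eta_0,d)$ and $\eta^\pm=(1\pm2s^{-1/8})\eta$. Let $F,G$ take values in $[0,1]$, with $F$ depending on the system up to time $t$ and $G$ on the system after time $t+s$. Then
$$E_\eta[FG]\le E_{\eta^\pm}[F]\,\big(E_{\eta^\pm}[G]+e^{-s^{1/9}}\big),$$
with sign $+$ if both are increasing and sign $-$ if both are decreasing.

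*Proof.* By the Markov property, we may replace $F$ and $G$ by their conditional expectations given the positions at times $t$ and $t+s$ respectively. These are still monotone.

We may also assume that they depend on a bounded region. Indeed, taking $P_\eta$-conditional expectations given the points in $B_n$ preserves monotonicity and does not increase the $P_{\eta^\pm}$-means, and we can then let $n\to\infty$.

Put $\epsilon=s^{-1/8}$ and $\tilde G=G+e^{-s^{1/9}}$. Take Poisson pairs $(x,y)$ of intensity $c\,p_s(x,y)\,dx\,dy$. Let $\zeta_1$ consist of their first coordinates and an independent Poisson process of intensity $a$. Let $\zeta_2$ consist of their second coordinates and an independent Poisson process of intensity $b$. Set $\Phi(a,b,c)=E[F(\zeta_1)\tilde G(\zeta_2)]$. With $D_x$ denoting the change on adding $x$, Russo's formula gives
$$\partial_c\Phi=\partial_a\Phi+\partial_b\Phi+\Gamma,\qquad\Gamma=\iint p_s(x,y)\,E[D_xF(\zeta_1)\,D_yG(\zeta_2)]\,dx\,dy.$$

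Suppose $b\ge\epsilon\eta$, and let $E'$ average over the independent part of $\zeta_2$. By (2.2) and Bernstein's inequality,
$$\Big|\int p_s(x,y)E'[D_yG]\,dy\Big|\le\epsilon E'G+E(|Z-1|-\epsilon)_+\le\epsilon E'\tilde G,$$
because $\epsilon^3s^{d/2}\ge s^{1/8}$. As $D_xF$ has constant sign, it follows that $|\Gamma|\le\epsilon|\partial_a\Phi|$. So $\Phi$ is non-decreasing in the direction $(1\pm\epsilon,1,-1)$ while $b\ge\epsilon\eta$.

For increasing functions this gives
$$\Phi(0,0,\eta)\le\Phi(0,\epsilon\eta,\eta)\le\Phi((1+\epsilon)\eta,(1+\epsilon)\eta,0).$$
For decreasing functions it gives
$$\Phi(0,0,\eta)\le\Phi(0,\epsilon\eta,(1-\epsilon)\eta)\le\Phi((1-\epsilon)^2\eta,\eta,0).$$
In both cases the last expression factorises. ∎

**Lemma 3 (recursion).** Given $C,c>0$, let $m_0$ be large and put $m_k=3^km_0$. Suppose that non-negative numbers $q_k$ satisfy $q_0\le m_0^{-2d-2}$ and $q_{k+1}\le Cm_k^{2d}q_k^2+Ce^{-m_k^c}$. Then $q_k\le\exp(-3^{ak})$, where $a=\min(c,1)/2$.

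*Proof.* The numbers $b_k=m_k^{2d+1}q_k$ satisfy $b_0\le e^{-1}$ and $b_{k+1}\le\frac12b_k^2+\frac12\exp(-3^{a(k+1)})$. Since $3^a\le2$, induction gives $b_k\le\exp(-3^{ak})$. ∎

## 3. The subcritical phase

**Proposition 4.** Put $\beta=217d$. For each compact $\mathcal I\subset(0,\bar\eta)$ there is $\alpha_0>0$ such that, for $\eta_*\in\mathcal I$, $\alpha\le\alpha_0$ and integers $T\ge\alpha^{-\beta}$,
$$\theta_T(\eta_*)\le\alpha^\beta\quad\Longrightarrow\quad\theta_{3T}(\eta_*-\alpha)\le\alpha\,\theta_T(\eta_*).$$
The constant $\alpha_0$ is uniform in the rates in the same sense as in Lemma 1.

*Proof of Theorem 1 for Brownian particles.* Apply the proposition repeatedly, on a slightly larger compact set, with times $3^kT$ and parameters $3^{-k/\beta}\alpha$. For $\alpha\le1/3$, each conclusion supplies the next hypothesis. With $K_1=\sum_{k\ge0}3^{-k/\beta}$, we obtain for small $\alpha$ and $T\ge\alpha^{-\beta}$:
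$$\theta_T(\eta_*)\le\alpha^\beta\ \Longrightarrow\ \theta_t(\eta_*-K_1\alpha)\text{ decays faster than every power of }t.\tag{3.1}$$
For $\eta_*$ slightly above $\eta_c$ and $\alpha=(\eta_*-\eta_c)/(2K_1)$, the conclusion is false. Hence $\theta_T(\eta_*)>\alpha^\beta$ for all large $T$, and (2.1) gives the lower bound on $\theta$.

Now let $\eta<\eta'<\eta_*<\eta_c$. By (2.1), $\theta_T(\eta_*)\to0$. By (3.1), $\theta_t(\eta')$ therefore decays faster than every power.

A path witnessing $A_{3m}$ either leaves $B_{m^2}$ by time $2m$, or continues from that box at time $2m$ to time $3m$. So for $\varrho\ge\eta$ with $\varrho^+=(1+2m^{-1/8})\varrho\le\eta'$, Lemmas 1 and 2 give
$$\theta_{3m}(\varrho)\le Cm^{2d}\theta_m(\varrho^+)^2+Ce^{-m^c}.$$
Start at density $\eta'$ and at a scale $m_0$ so large that the successive densities stay above $\eta$. Lemma 3 and (2.1) give the bound on the lifetime.

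To reach distance $t$, a path must either last for time $\sqrt t$ or move $c\sqrt t$ in one unit of time. So the bound on the range follows from Lemma 1, and it transfers to $P^0_\eta$ as in (2.1). ∎

### 3.1 Two inequalities on Poisson space

Let $\omega$ be a Poisson process of intensity $\eta\nu$, where $\nu$ is a finite measure. Write
$$D_wG=G(\omega+w)-G(\omega),\qquad\mathcal E(G)=\eta\int E(D_wG)^2\,\nu(dw).$$
Constants are uniform for $\eta$ in a compact subset of $(0,\infty)$, and $\epsilon\in(0,1]$.

The first lemma is a one-sided, sprinkled form of a transport-information inequality in the sense of [GLWY].

**Lemma 5.** If $u\ge0$ and $0\le D_wu\le\gamma$ everywhere, then for all $G\in L^2$,
$$E_\eta[G^2u]\le E_\eta[G^2]\,E_{(1+\epsilon)\eta}[u]+\frac{2\gamma}\epsilon\,\mathcal E(G).$$

*Proof.* By truncation, assume $u$ and $G$ are bounded. Let $u_t(\omega)$ be the mean of $u$ after keeping each point with probability $e^{-t}$ and adding a Poisson process of intensity $(1-e^{-t})(1+\epsilon)\eta\nu$. Then $0\le D_wu_t\le e^{-t}\gamma$ and $u_t\to E_{(1+\epsilon)\eta}u$. Moreover
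$$\partial_tu_t=(1+\epsilon)\eta\int D_wu_t\,\nu(dw)-\sum_{w\in\omega}D_wu_t(\omega-w).$$
By Mecke,
$$-\partial_tE_\eta[G^2u_t]=\eta\int E_\eta\big[(D_w(G^2)-\epsilon G^2)\,D_wu_t\big]\,\nu(dw).$$
Since $D_w(G^2)=2GD_wG+(D_wG)^2\le\epsilon G^2+2\epsilon^{-1}(D_wG)^2$, the right side is at most $2\epsilon^{-1}\gamma e^{-t}\mathcal E(G)$. Integrate over $t$. ∎

**Lemma 6.** Let $0\le h\le1$, and let $S$ be a set with $V=\nu(S)\ge\epsilon^{-2}$. Then for all $G\in L^2$,
$$\frac1V\int_SE[G^2D_wh]\,\nu(dw)\le C\epsilon\,(EG^2+\mathcal E(G)).$$

*Proof.* Again assume $G$ is bounded. Write
$$G^2D_wh=D_w(G^2h)-h(\omega+w)\,D_w(G^2).$$
By Mecke, the average over $S$ of the first term has mean at most $E[G^2u]$, where $u=(\omega(S)/(\eta V)-1)_+$. Lemma 5 bounds this, since $0\le D_wu\le C\epsilon^2$ and $E_{(1+\epsilon)\eta}u\le C\epsilon$. The second term is at most $\epsilon G^2+\epsilon^{-1}(D_wG)^2$. It contributes at most $\epsilon EG^2+\mathcal E(G)/(\epsilon\eta V)$. ∎

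### 3.2 The future of one particle

We first pass to a finite system whose randomness is carried by individual particles. Replace $\mathbb R^d$ by a torus of side $N$. In the finite-rate model, give each particle a fresh uniform label in $\{1,\dots,N\}$ at every integer time, and $N$ independent Poisson clocks of rate $\lambda$. When its $k$-th clock rings, it transmits to the particles in contact with it that have label $k$.

Lemma 1 still holds for $k\le N/10$, because the chains in its proof have distinct senders. With high probability only boundedly many particles matter for $A_T$, and when their labels are distinct their marks have the original law. Hence $\theta_T$ converges to its original value as $N\to\infty$.

It therefore suffices to prove Proposition 4 for $N$ large compared with $T$, with constants independent of $N$, assuming $\theta_T(\eta_*)\le2\alpha^\beta$. The system is now a Poisson process $\omega$ of marked trajectories $w$, with finite intensity $\eta\nu$.

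Put $\epsilon=\alpha^7$ and let $\eta\in[\eta_*-\alpha,\eta_*-\alpha/2]$. For small $\alpha$,
$$\theta_T((1+2\epsilon)\eta)\le2\epsilon^{31d},\qquad T\ge\epsilon^{-31d}.\tag{3.2}$$

Let $f=1_{A_{3T}}$. Let $w^t$ be the particle $w$ removed from the system after time $t$. Then $f(\omega+w^t)$ is non-decreasing in $t$, and $f(\omega+w^0)=f(\omega)$. Let $E_t$ denote the average obtained by resampling all motions and marks after time $t$, including those of $w$.

Fix a mesh $\tau$ with $1/\tau\in\mathbb N$. For $t\in\{0,\tau,\dots,T\}$ define
$$R_t=E_t[f(\omega+w)-f(\omega+w^t)],\qquad\hat R_t=E_{t+\tau}[f(\omega+w)-f(\omega+w^t)].$$
Thus $R_t$ is the conditional probability that the future of $w$ is pivotal. Both variables lie in $[0,1]$, and
$$E_t\hat R_t=R_t,\qquad R_{t+\tau}\le\hat R_t.\tag{3.3}$$
Let $\mathcal T_t$ be the event that no particle of $\omega+w$ moves more than $1$ during $[t,t+\tau]$.

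**Lemma 7.** For every fixed $w$, every $G\in L^2(P_\eta)$ and $\rho\in\{R_t,\hat R_t\}$,
$$E[G^2\rho\,1_{\mathcal T_t}]\le C\epsilon\,(EG^2+\mathcal E(G)).$$

*Proof.* Let $t_1\in\{t,t+\tau\}$ be the conditioning time in the definition of $\rho$. Put $x=w(t_1)$, $s=\epsilon^{-10}$ and $t'=\lceil t_1+s\rceil\le2T$. Let $Q=(x+B_{2s})\times[t,t']$. Let $f^Q$ indicate that $A_{3T}$ has a witness whose trace avoids $Q$. Then
$$f(\omega+w)-f(\omega+w^t)\le\big[f^Q(\omega+w)-f^Q(\omega+w^t)\big]+1_{H_1}+1_{H_2},$$
where the following events refer to $\omega+w$:

* $H_1$: an open path from $x+B_{2s^3}$ at time $t'$ reaches time $3T$.
* $H_2$: for every $1\le k\le\lceil s\rceil$, an open trace crosses the annulus $\{ks^2\le|y-x|_\infty\le(k+1)s^2\}$ during $[t,t']$.

We bound $E_{t_1}$ of the three terms on $\mathcal T_t$.

*The first term.* Except with probability $Ce^{-cs}$, the particle $w$ stays in $x+B_s$ during $[t,t']$. That part of its life is then irrelevant to $f^Q$, which sees only $w^t$ and the part of $w$ after $t'$.

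Let $\pi$ be the normalised restriction of $\nu$ to $\{w':w'(t_1)\in x+B_{\epsilon^{-2}}\}$. The part of $w$ after $t'$ and the part of $w'\sim\pi$ after $t'$ have laws within total variation distance $C\epsilon^{-2}/\sqrt s\le C\epsilon$. Adding the earlier part of $w'$ can only increase $f^Q$. So the first term contributes at most
$$\int D_{w'}h\,\pi(dw')+C\epsilon,\qquad\text{where }h(\omega)=E_{t_1}f^Q(\omega+w^t).$$
The function $h$ is increasing and takes values in $[0,1]$.

*The second term.* Let $u_1(\omega)$ be the conditional probability at time $t_1$ that $H_1$ holds for $\omega$, after an independent Poisson process of intensity $\epsilon\eta$ is added at time $t'$. Conditionally at time $t_1$, the position at time $t'$ of any extra particle has density at most $Cs^{-d/2}$. Apply (2.2) to the added process to get
$$0\le D_{w'}u_1\le C(\epsilon s^{d/2})^{-1/2}\le C\epsilon^2.$$
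So this term contributes at most $u_1(\omega+w)\le u_1(\omega)+C\epsilon^2$. By (3.2) and a union bound,
$$E_{(1+\epsilon)\eta}u_1\le Cs^{3d}\epsilon^{31d}=C\epsilon.$$

*The third term.* Delete the particles that move more than $1$ during $[t,t_1]$; on $\mathcal T_t$ there are none. Let $u_2(\omega)$ be $E_{t_1}$ of the fraction of the annuli that are then crossed during $[t,t']$.

An extra particle affects only the annuli that it approaches during $[t,t']$. If it is not deleted, their expected number is bounded. Thus $0\le D_{w'}u_2\le C/s\le C\epsilon^2$, and this term contributes at most $u_2(\omega)+C\epsilon^2$. Crossing an annulus requires moving $s/3$ in some unit of time, so Lemma 1 gives $E_{(1+\epsilon)\eta}u_2\le C\epsilon$.

Altogether,
$$\rho\,1_{\mathcal T_t}\le\int D_{w'}h\,\pi(dw')+u_1+u_2+C\epsilon.$$
Apply Lemma 6 to the integral and Lemma 5 to $u_1$ and $u_2$. ∎

### 3.3 Proof of Proposition 4

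Let $\mathbf E$ and $\|\cdot\|$ denote the integral and the $L^2$ norm in $(\omega,w)$ with respect to $P_\eta\otimes\eta\nu$. Russo's formula gives
$$J:=\eta\,\theta_{3T}'(\eta)=\mathcal E(f)=\mathbf ER_0.$$
Put $f_t=E_tf$ and $\Delta_t=\hat R_t-R_t$. Sums below run over $t\in\{0,\tau,\dots,T-\tau\}$.

**Step 1: reduction to low order.** Let $\Pi_n$ be the projection, in the variable $\omega$, onto the chaoses of order at most $n$. We use three standard facts:

* $\mathcal E(G)=\sum_kk\,E[(G^{(k)})^2]$, where $G^{(k)}$ is the component of order $k$.
* $D_w\Pi_n=\Pi_{n-1}D_w$.
* $\Pi_n$ commutes with conditioning on $\mathcal F_t$. Indeed, the Ornstein–Uhlenbeck semigroup is self-adjoint and preserves $\mathcal F_t$-measurability.

So $F_t=\Pi_nf_t$ is a martingale, and $\operatorname{Var}f_T\le\operatorname{Var}F_T+J/n$.

Given $\mathcal F_t$, the particles evolve independently. Let $M_t$ average over the future of $w$ alone after time $t$. The conditional Efron–Stein inequality and the Mecke equation give
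$$E(F_{t+\tau}-F_t)^2\le\|(1-M_t)D_wF_{t+\tau}\|^2=\|(1-M_t)\Pi_{n-1}\Delta_t\|^2\le\|\Pi_n\Delta_t\|^2.$$
The equality holds because $\Delta_t-D_wf_{t+\tau}$ does not depend on $w$ after time $t$. The Poincaré inequality gives $\operatorname{Var}F_0\le\|\Pi_nR_0\|^2$. Therefore
$$\operatorname{Var}f_T\le\frac Jn+\|\Pi_nR_0\|^2+\sum_t\|\Pi_n\Delta_t\|^2.\tag{3.4}$$

**Step 2: small pivotal probabilities.** For $0<\delta\le1$, put $\psi(x)=\delta^2-(\delta-x)_+^2$. On $[0,1]$ this function is concave and non-decreasing, with $0\le\psi(x)\le2\delta x$. By (3.3),
$$\psi(R_{t+\tau})\le\psi(\hat R_t)\le\psi(R_t)+\psi'(R_t)\Delta_t-\Delta_t^2\,1\{R_t\vee\hat R_t\le\delta\}.$$
The linear term has integral zero. Summing over $t$ gives
$$\sum_t\mathbf E[\Delta_t^2;\,R_t\vee\hat R_t\le\delta]\le2\delta J.\tag{3.5}$$
The case $\delta=1$ gives $\sum_t\|\Delta_t\|^2\le2J$.

**Step 3: large pivotal probabilities.** Let $\mathcal B_t=\mathcal T_t\cap\{R_t\vee\hat R_t>\delta\}$ and fix $w$. If $G=\Pi_nG$, then $\mathcal E(G)\le nEG^2$, so Lemma 7 gives
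$$E[G^21_{\mathcal B_t}]\le C\epsilon n\delta^{-1}EG^2.$$
Thus the operator $1_{\mathcal B_t}\Pi_n$ has squared norm at most $C\epsilon n/\delta$. So does its adjoint $\Pi_n1_{\mathcal B_t}$, and hence
$$\sum_t\|\Pi_n(1_{\mathcal B_t}\Delta_t)\|^2\le C\epsilon n\delta^{-1}J.\tag{3.6}$$

**Step 4: conclusion.** What remains of $\Delta_t$ is supported on $\mathcal T_t^c$. For fixed $N$, we have $\mathbf E1_{\mathcal T_t^c}=o(\tau)$ uniformly in $t$. The same three-way splitting applies to $R_0$, using $\mathbf E[R_0^2;R_0\le\delta]\le\delta J$ and $\|R_0\|^2\le J$.

Insert these bounds into (3.4) and let $\tau\to0$. With $\delta=\epsilon^{1/3}$ and $n=\lceil\epsilon^{-1/3}\rceil$, we get
$$\operatorname{Var}f_T\le C\Big(\frac1n+\delta+\frac{\epsilon n}\delta\Big)J\le C\alpha^{7/3}\,\theta_{3T}'(\eta).$$
On the other hand, $f_T$ vanishes outside $A_T$ and has mean $\theta_{3T}$. By Cauchy–Schwarz,
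$$\operatorname{Var}f_T\ge\frac{\theta_{3T}^2}{\theta_T}-\theta_{3T}^2\ge\frac{\theta_{3T}^2}{2\theta_T}.$$
Consequently $-(1/\theta_{3T})'\ge c\alpha^{-7/3}/\theta_T(\eta_*)$ on $[\eta_*-\alpha,\eta_*-\alpha/2]$. Integrating gives $\theta_{3T}(\eta_*-\alpha)\le C\alpha^{4/3}\theta_T(\eta_*)$. For small $\alpha$ this proves the proposition. ∎

### 3.4 The lattice models

Here the particles are rate-one simple random walks on $\mathbb Z^d$, with Poisson$(\eta)$ particles per site. In [KS], transmission occurs when one particle jumps onto the site of another, and all recovery marks are effective. In [BS], particles sharing a site transmit instantly, and a particle recovers only when alone. In both models open paths are local and are preserved by adding particles.

Lemma 1 holds at every density. Outside an event of probability $Ce^{-c\sqrt k}$, no site of $B_{2k}$ holds more than $\sqrt k$ particles during $[0,1]$. The jumps from these sites are then dominated by independent Poisson clocks of rate $\sqrt k$. A trace of diameter $k$ needs $\lceil k/2\rceil$ successive jumps along a self-avoiding path. The expected number of such chains is at most $C(2d\sqrt k)^{\lceil k/2\rceil}/\lceil k/2\rceil!$.

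The rest of Sections 2 and 3 uses only the following properties of the motion:

* $\|p_s\|_\infty\le Cs^{-d/2}$ and $\|p_s(x,\cdot)-p_s(y,\cdot)\|_1\le C|x-y|/\sqrt s$.
* The maximal displacement in time $s+2$ has mean $O(\sqrt s)$, and exceeds $s/2$ with probability at most $Ce^{-cs}$.
* The maximal displacement in time $\tau$ exceeds $1$ with probability $o(\tau)$.

All three hold for the random walk. So the proof of (1.1) applies with $\bar\eta=\infty$, and Theorem 1 is proved. ∎

## 4. The supercritical phase

Throughout this section $\mu<\infty$.

### 4.1 Moves at a diffusive or faster scale

Given $a$ and $T$, the *core* of a particle is its marked trajectory between its first and last visits to $S_a$ during $[0,T]$.

**Lemma 8.** Let $\eta<\eta'$. There is $K_0=K_0(\eta'/\eta)$ with the following property. Let $E$ be an increasing event determined by the cores and the transmission marks between them. Then $P_\eta(E)$ is at most the probability of $E$ at density $\eta'$ in either of these systems:

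(i) only the particles starting in $S_{a+K_0\sqrt T}$ are kept;

(ii) all particles have drift $ve_1$, provided $a\le\sqrt T$ and $|v|\le1/(K_0\sqrt T)$.

*Proof.* The cores form a Poisson process. Under the intensity measure on trajectories, condition on a core that begins at time $t>0$. By the strong Markov property, the initial distance $h$ from $S_a$ has density proportional to the first-passage density, that is, to $he^{-h^2/2t}$. Its mean is at most $2\sqrt T$. By time reversal, the same holds for the final distance.

In (i), Markov's inequality shows that the intensity of cores is multiplied by at least $1-2/K_0$. In (ii), it is multiplied by the conditional mean of $\exp(v(w_1(T)-w_1(0))-v^2T/2)$. By Jensen's inequality this is at least $\exp(-6|v|\sqrt T-v^2T/2)$. For large $K_0$, both factors exceed $\eta/\eta'$. ∎

Given $n,L,T$ and a closed orthant, we define two kinds of *move*. Each asks for an open trace starting in $B_n$ at time $0$.

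* In a *waiting move*, the trace stays in $B_L$ until time $T$ and is then in the orthant.
* In a *side move in coordinate $i$*, the trace stays in $B_{L+2r}$ until, by time $2T$, it reaches a point $y$ of the orthant with $|y_i|\ge L$.

**Lemma 9.** Let $\eta_c<\eta_0<\eta_1<\bar\eta$. There is an integer $\kappa$ with the following property. For every $\delta\in(0,1)$ there is $n$ such that, for each large integer $L$ and some integer $T\in[\sqrt L,\kappa L^2]$, every move has $P_{\eta_1}$-probability greater than $1-\delta$.

*Proof.* Put $\delta_1=(\delta/2)^{d2^d}$. By ergodicity, choose $n$ so that the infection from $B_n$ survives with $P_{\eta_0}$-probability at least $1-\delta_1^2$.

Let $\mathrm{Top}(t)$ be the event that a trace from $B_n$ stays in $B_L$ until time $t$. Let $\mathrm{Side}(t)$ be the event that such a trace reaches sup norm $L$ by time $t$. Survival implies one of these increasing events, so Harris' inequality gives
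$$P_{\eta_0}(\mathrm{Top}(t)^c)\,P_{\eta_0}(\mathrm{Side}(t)^c)\le\delta_1^2.$$

Let $T$ be the largest integer at most $\kappa L^2$ with $P_{\eta_0}(\mathrm{Top}(T))\ge1-\delta_1$. By Lemma 1, $T\ge\sqrt L$ for large $L$. If $T<\kappa L^2$, the display gives $P_{\eta_0}(\mathrm{Side}(T+1))\ge1-\delta_1$.

If $T=\kappa L^2$, apply Lemma 8(ii) to $\mathrm{Top}(T)$ with $a=2L$ and $v=-3L/T$. This is allowed once $\kappa$ is large in terms of $\eta_1/\eta_0$. The drifted system is the original one seen from a moving frame. In the original frame, the resulting trace ends in $\{x_1\ge2L\}$.

In either case, $\mathrm{Top}(T)$ and $\mathrm{Side}(2T)$ have $P_{\eta_1}$-probability at least $1-\delta_1$. Each is a union of at most $d2^d$ moves, which are increasing and equally likely. By Harris' inequality, each move fails with probability at most $\delta/2$. ∎

### 4.2 Restarting the infection

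Fix $n$, $\delta\in(0,1/10]$ and densities $\eta'<\eta''<\bar\eta$. We let $L\to\infty$.

A *plan* is an event of the following form: among the particles starting in a set $W$, the infection started from those in $B_n$ has a specified property. The property must be preserved when particles or initial infections are added. We require $W=\mathbb R^d$ or $B_n\subset W\subset B_{L^2}$. Consider a bounded number of plans with a common $W$, possibly depending on $L$, each of $P_{\eta'}$-probability at least $1-\delta$.

Call a particle *steady* at a given time if, during the preceding time $\tau$, it had no recovery mark and stayed within distance $r$ of its present position. Fix $\tau\in(0,1)$ so that all particles in $B_n$ are steady with $P_{\eta'}$-probability at least $1-\delta$. With $c$ from Lemma 1, put
$$s=\lceil\sqrt{\log L}\rceil,\qquad V=\lceil(\log L)^{2/c}\rceil,\qquad N=\frac{\log L}{\sqrt{\log\log L}}.$$

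For a plan $E$ and $z=(x,t)\in\mathbb Z^d\times\mathbb N$, let $E_z$ be its translate by $(x,t+s)$, modified so that only steady particles are initially infected. Then $E_z$ is increasing, depends on the system after time $t+s-1$, and satisfies $P_{\eta'}(E_z^c)\le2\delta$.

Write $C_x=x+[0,1)^d$. Call $z$ *good* if, for every plan, the particles lying in $(x+W+B_L)\setminus C_x$ at time $t$ realise $E_z$ by themselves with probability at least $1-6\delta$, given their positions. Otherwise call $z$ *bad*. Badness is a decreasing event.

A *bad chain* is a sequence of bad points $(x_j,t+j)$, $0\le j\le\lceil L^{1/10}\rceil$, with $|x_{j+1}-x_j|_\infty\le V$.

A space-time box $\mathcal R\subset B_{L^3}\times[0,L^3]$ is *calm* if both of the following hold:

* Every open trace of duration at most $1$ starting within distance $1$ of $\mathcal R$ has diameter less than $V$.
* For every lattice point $(x,t)\in\mathcal R$, the box $x+B_n$ holds at most $N$ particles at time $t+s$.

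The next lemma is a form of the principle, used in [KS], that every path meets typical parts of the medium.

**Lemma 10.** At any fixed density in $[\eta'',\bar\eta)$, the probability that $\mathcal R$ is not calm or contains a bad chain decays faster than every power of $L$.

*Proof.* For calmness, use Lemma 1 and the Poisson tail bound.

Put $\tilde\eta=(\eta'+\eta'')/2$. Let $g$ be the probability of $E_z^c$ given all positions at time $t$, and let $A=\{g>5\delta\}$. This event is decreasing. Lemma 2, with gap $s-1$, gives
$$5\delta P_\eta(A)\le P_\eta(A\cap E_z^c)\le\tfrac52\delta\,P_{\eta^-}(A)\qquad\text{whenever }\eta^-\ge\eta'.$$
Iterating from $\tilde\eta$ down to $\eta'$ gives $P_{\tilde\eta}(A)\le2^{-cs^{1/8}}$.

The probability that $A$ holds after emptying $C_x$ is at most $e^{\tilde\eta}P_{\tilde\eta}(A)$. Deleting the particles outside $x+W+B_L$ raises $g$ by at most the conditional probability that one of them is in $x+W$ at time $t+s$. The mean of that probability is at most $e^{-L}$. Hence, for large $L$,
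$$P_{\tilde\eta}(z\text{ is bad})\le C2^{-cs^{1/8}}\le V^{-2d-2}.$$

Let $q(m,\eta)$ be the probability that a sequence of bad points as above, with $m$ steps, starts at the origin. For $m\ge V$, apply Lemma 2 to the first and last thirds of a sequence with $3m$ steps:
$$q(3m,\eta)\le Cm^{2d}q(m,\eta^-)^2+e^{-m^{1/9}}.$$
Start with $m_0=V$ at density $\tilde\eta$. For large $L$, the successive densities stay below $\eta''$. Lemma 3 and a union bound over starting points finish the proof. ∎

Let $D$ be a set of lattice points of $\mathcal R$. The infection is *present in $D$* if, at $\lceil L^{1/4}\rceil$ consecutive integer times $t$, one open trace from an infected particle lies in a cube $C_{x_t}$ with $(x_t,t)\in D$.

A plan $E$ is *launched from* $z=(x,t)$ if $E_z$ is realised by a set of particles whose steady members in $x+B_n$ are all infected at time $t+s$. The actual infection then has the translated property.

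**Lemma 11 (restart).** Let $L$ be large. For any initial positions and infection states, any $D$ and any plan $E$, the following has probability at most $7\delta$: the box $\mathcal R$ is calm and has no bad chain, the infection is present in $D$, and $E$ is launched from no point of $D$.

*Proof.* We make attempts until one succeeds. An attempt is made at the first integer time $t$, at least $s$ after the previous attempt, at which some good point $z=(x,t)\in D$ has an infected particle $u$ in $C_x$. Ties are broken by a fixed rule.

The attempt has two requirements. The first is that $u$ has no recovery mark in $[t,t+s]$ and that, for every $y\in x+B_n$, it spends time at least $\tau'$ within distance $r$ of $y$ during $[t+s-\tau,t+s]$. For a suitable fixed $\tau'>0$, the support theorem shows that this has probability at least $ce^{-Cs}$.

When this happens, each other steady particle in $x+B_n$ at time $t+s$ has been in contact with $u$ for time $\tau'$ in that last interval. Given the trajectories, each receives a transmission from $u$ there, independently, with probability at least $p=1-e^{-\lambda\tau'}$.

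If there are at most $N$ such particles, the second requirement is that all of them receive a transmission and that an auxiliary coin shows heads. Choose the bias so that this has probability exactly $p^N$, given everything except the outgoing marks of $u$ in $[t,t+s]$. If there are more than $N$, use only a coin of bias $p^N$.

Given the past, success is therefore independent of the motions and mutual marks of the particles other than $u$. Its probability is at least $q=ce^{-Cs}p^N=L^{-o(1)}$.

Since $z$ is good, conditionally on success the particles outside $C_x$ fail to realise $E_z$ with probability at most $6\delta$. Summing over the possible first successes gives a total error of at most $6\delta$. Apart from this error, a success in a calm box launches $E$.

Finally, suppose the box is calm, there is no bad chain and the infection is present. The witnessing trace then meets a good point in every $\lceil L^{1/10}\rceil+1$ consecutive times. So at least $L^{1/8}$ attempts are made unless one succeeds. The probability that so many attempts are made and fail is at most $(1-q)^{L^{1/8}}\to0$. ∎

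### 4.3 A block lemma

Associate the site $z=(i,j)\in\mathbb Z\times\mathbb N$ with the space-time point $(iLe_1,jH)$. Oriented paths take steps $(i,j)\to(i',j+1)$ with $|i'-i|\le1$.

**Lemma 12.** For every $K\ge2$ there are $\delta_0,\Lambda_0>0$ with the following property. Let $\Lambda\ge\Lambda_0$, let $\eta,L\in[1/K,\Lambda]$, and let $1\le H\le KL^2$. Suppose events $X_z^+,X_z^-,Y_z$ satisfy:

(a) $X_z^\pm$ is the translate of $X_0^\pm$. The event $X_0^+$ is increasing and $X_0^-$ is decreasing. Both depend only on the evolution during $[0,2H]$ of the particles visiting $S_{KL}\cap B_\Lambda$ in that time. Also $P_{(1\pm1/K)\eta}(X_0^\pm)\le\Lambda^{-40}$.

(b) $Y_{(i,j)}\in\mathcal F_{(j+2)H}$. For every finite set $U$ of integers pairwise more than $2K$ apart,
$$P_\eta\Big(\bigcap_{i\in U}Y_{(i,j)}\,\Big|\,\mathcal F_{jH}\Big)\le\delta_0^{|U|}.$$

Call $z$ open if none of its three events occurs. With $P_\eta$-probability at least $3/4$, open oriented paths from the origin reach a site $(i,j)$ with $i\ge j/4$ for every large $j$, and reach $(0,j)$ for infinitely many $j$.

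*Proof.* Let $m_0$ be even and large in terms of $K$, and put $m_{k+1}=2\lfloor m_k^{3/2}/2\rfloor$. Write $Q_k(z,a)=z+[-am_k,am_k]\times[0,am_k]$.

We define defects separately for each of the types $X^+$, $X^-$ and $Y$. A site $z$ is a *$0$-defect* if an event of that type occurs in $Q_0(z,2)$. It is a *$(k+1)$-defect* if $Q_{k+1}(z,3/2)$ contains two $k$-defects at distance at least $9m_k$. Being a $k$-defect depends only on the events in $Q_k(z,2)$.

*Step 1: a site is a $k$-defect of a given type with probability at most $m_k^{-20}$.*

For type $Y$, a defect has a witness of $2^k$ sites, pairwise at distance at least $5m_0$, at which $Y$ occurs. The number $N_k$ of possible witnesses satisfies $N_{k+1}\le Cm_{k+1}^4N_k^2$. Since $\sum_k2^{-k}\log m_k<\infty$, we have $N_k\le C(m_0)^{2^k}$. At least half of the sites of a witness lie in rows of one parity. Applying (b) row by row bounds its probability by $\delta_0^{2^{k-1}}$. The claim follows for small $\delta_0$.

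For types $X^\pm$, a union bound proves the claim at density $(1\pm1/K)\eta$, up to and including the first level with $m_k\ge\Lambda$. Beyond that level, use densities with $\eta_k=(1\pm2m_k^{-1/8})\eta_{k+1}$. For large $\Lambda$ they remain on the same side of $\eta$. Let $p_k$ be the defect probability at density $\eta_k$.

Consider two sites at distance at least $9m_k$. If their rows differ by at least $9m_k$, apply Lemma 2. Otherwise the relevant regions are at least $4m_kL$ apart and lie in a time interval of length at most $12Km_kL^2$. The expected number of particles visiting both is at most $m_k^Ce^{-cm_k/K}$, and the particles visiting only one or only the other are independent. Thus
$$p_{k+1}\le Cm_k^6(p_k^2+m_k^{-40})\le m_{k+1}^{-20}.$$

*Step 2: crossings.* We link crossings as in [D]. Put
$$v_0=b_0=1,\qquad b_{k+1}=100m_k,\qquad v_{k+1}=v_k-100b_k/m_k.$$
For large $m_0$ we have $v_k\ge1/2$ and $b_k\le10^{-4}m_k$ for all $k$.

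A *right $k$-crossing at $z$* is an open oriented path of $m_k$ steps that starts in the row of $z$ and stays within $b_k$ of the line $z+(v_kj,j)$. Left crossings are the mirror images. We claim that both exist if $z$ is not a $k$-defect of any type. This is clear for $k=0$.

For the induction step, put $h=m_k/2$ and $z_l=z+(\lfloor v_{k+1}lh\rfloor,lh)$ for $0\le l\le m_{k+1}/h$. Suppose there are right $k$-crossings $\pi_l$ at the sites $z_l$, and left $k$-crossings at the sites $z_l+(\lfloor h/2\rfloor,0)$.

On their common rows, $\pi_{l-1}$ lies to the right of $\pi_l$, because their lines are $50b_k\pm1$ apart. During these rows, the $l$-th left crossing passes from the right of both to the left of both. One can switch between two oriented paths where they cross. So we can pass from $\pi_{l-1}$ to $\pi_l$ while staying between them. This gives a path within $200b_k$ of the line $z+(v_{k+1}j,j)$.

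Translate this construction horizontally by $0$, $20m_k$, $40m_k$ and $60m_k$. Base sites from different translates are at distance at least $9m_k$. If $z$ is not a $(k+1)$-defect, each type therefore spoils at most one translate. A remaining translate gives the required crossing. Left crossings are symmetric.

*Step 3: paths from the origin.* By Step 1, with probability at least $3/4$ there is no $k$-defect in $Q_{k+1}(0,2)$ for any $k$. The untranslated construction then gives, inductively, right $(k+1)$-crossings that start exactly at the origin and stay within $200b_k$ of their lines. These satisfy $i\ge j/4$ for $m_k\le j\le m_{k+1}$.

The left $k$-crossing at $(\lfloor m_k/4\rfloor,0)$ crosses the right $k$-crossing from the origin. It later passes through column $0$, in a row $j\ge m_k/5$. ∎

### 4.4 Proof of Theorem 2

Say that an infection has property $\mathsf P_v$ if $\liminf\operatorname{rad}(I_t)/t\ge v$ and some bounded set contains infected particles at arbitrarily large times.

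**Step 1: positive probability.** Fix densities
$$\eta_c<\eta_0<\eta_1<\eta_2<\eta_3<\eta_4<\eta<\eta_5<\bar\eta.$$
Take $\kappa,n,L,T$ from Lemma 9, applied with $\delta/2$. The constants $\kappa,K',K''$ below do not depend on $\delta$ or $L$.

By Lemma 8(i) and a Gaussian tail bound, there is $K'$ such that, for large $L$, each move has $P_{\eta_2}$-probability at least $1-\delta$ using only the particles starting in $W=S_{K'L}\cap B_{L^2}$. Use these moves as plans, with $\eta'=\eta_2$ and $\eta''=\eta_3$.

Put $H=20dT$, $\mathcal R=B_{9L}\times[0,H+3T]$ and $\varsigma=1/(1000d)$. A *cell* is the set of lattice points of $\mathcal R$ in $(y+B_{\varsigma L})\times[t-\varsigma T,t+\varsigma T]$. Here $(y,t)$ ranges over a grid in $B_{8L}\times[0,H]$ with spacings $\varsigma L/2$ and $\varsigma T/2$. The number of cells depends only on $d$.

The *local population* of site $0$ consists of the particles starting in $S_{K''L}$. Define the following events.

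* $X_0^-$: the local population has a bad chain in $\mathcal R$.
* $X_0^+$: the box $\mathcal R$ is not calm, or a particle outside the local population visits $B_{5L}$ before time $L^{1/3}$.
* $Y_0$: for the local population evolving alone, the event in Lemma 11 occurs for some cell and some plan.

For other sites, translate these definitions. The local population at $(i,j)$ starts from its actual infection states at time $jH$.

Bad chains in $\mathcal R$ depend only on positions in $S_{(K'+10)L}\cap B_{2L^2}$. Choose $K''$ by Lemma 8(i), for the densities $\eta_3<\eta_4$ and time $2H\le40d\kappa L^2$. Then Lemma 10 shows that $P_{\eta_4}(X_0^-)$ decays faster than every power of $L$. So does $P_{\eta_5}(X_0^+)$, by Lemma 10 and a Gaussian tail bound.

By Lemma 11, $P(Y_{(i,j)}\mid\mathcal F_{jH})\le C_d\delta$. Sites in one row more than $2K''$ apart have disjoint local populations, so their events $Y$ are conditionally independent. Thus Lemma 12 applies with $\Lambda=2L^2$. We choose first $K$, then $\delta$, then $n$, and finally $L$.

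Start the infection from all particles in $B_n$. Call $(i,j)$ *occupied* if an open trace starts at time $jH$ from an infected particle and stays in $iLe_1+B_{4L}$ for time $L^{1/3}$. The origin is occupied with probability at least $1-\delta$.

We claim that the three successors of an open occupied site are occupied. By translation, consider site $0$ and a target $a\in\{-Le_1,0,Le_1\}$. Since $X_0^+$ fails, the occupying trace is open in the local population.

Suppose an infected trace of the local population, of duration at least $L^{1/3}$, passes through $(y,t)\in B_{8L}\times[0,H]$. By calmness, the infection is present in the nearest cell. Since $X_0^-$ and $Y_0$ fail, any desired move is launched, starting within $2\varsigma L$ of $y$ and within $2\varsigma T$ of $t$. The new trace again lasts at least $L^{1/3}$, by calmness for a side move and because $T\ge\sqrt L$ for a waiting move. So the procedure can be repeated from its endpoint.

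Always choose the orthant that points towards $a$. Let $\rho_i$ be the distance to $a$ in coordinate $i$. Any move changes it to at most $\max(\rho_i,L)+3\varsigma L$. A side move in coordinate $i$ changes it to at most $\max(\rho_i-L,L)+3\varsigma L$.

Initially $\rho_i\le5L$. Make four side moves in each coordinate, which takes time at most $9dT$. Then make waiting moves until time $H-T/2$ is passed. There are at most $25d$ moves, so the errors total less than $L/10$, and all traces stay in $B_{8L}$. The waiting traces stay within $2.1L$ of $a$, and one of them includes a time within $2\varsigma T$ of $H-T/2$. A last waiting move from that point stays in $a+B_{4L}$ and covers $[H,H+L^{1/3}]$. This proves the claim.

By Lemma 1 and Borel–Cantelli, open traces of duration $H$ in $B_{j^2}\times[0,jH]$ almost surely have diameter $o(j)$. Following ancestors backwards therefore extends the radius bound from the times $jH$ to all times. So the infection from $B_n$ has property $\mathsf P_v$, with $v=L/(4H)$, with probability at least $1/2$.

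**Step 2: almost surely on survival.** Apply Step 1 at a density $\eta'\in(\eta_c,\eta)$ to obtain $v>0$. By ergodicity, for each $\delta$ there is $n$ such that the infection from $B_n$ has property $\mathsf P_v$ with $P_{\eta'}$-probability at least $1-\delta$. Use this event as a plan, with $W=\mathbb R^d$ and $\eta''=\eta$. Let $\mathcal R=B_L\times[0,L^{1/3}]$, and let $D$ consist of all its lattice points.

Start the infection from the $k$-th nearest particle to the origin. If that particle starts in $B_{L/2}$, the infection survives and $\mathcal R$ is calm, then the infection is present in $D$. A launch implies $\mathsf P_v$. By Lemmas 10 and 11, survival without $\mathsf P_v$ has probability at most $7\delta+o(1)$ as $L\to\infty$. Hence it has probability zero. This holds for every $k$, and the Mecke equation transfers it to $P_\eta^0$.

Finally, whenever an infected particle is in a fixed bounded set, it has probability bounded below of reaching a given ball within unit time without recovering. The conditional Borel–Cantelli lemma gives the assertion about every ball. ∎

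## 5. The critical density

*Proof of Theorem 3.*

**Finiteness for $\lambda<\infty$.** Put $L=r/(4\sqrt d)$, $H=1$ and $U_i=iLe_1+[0,L)^d$. Call $(i,j)$ occupied if $U_i$ contains at least $N$ infected particles at time $j$.

Let $X^+$ be empty. Let $X^-_{(i,j)}$ be the event that one of $U_{i-1},U_i,U_{i+1}$ has fewer than $N^2$ particles at time $j$. Let $Y_{(i,j)}$ be the event that the site is occupied and $X^-_{(i,j)}$ fails, but the particles of these three cubes, evolving alone, fail to occupy all three successors.

Select $N$ infected particles in $U_i$. With probability tending to $1$ as $N\to\infty$, one of them moves less than $r/2$ and has no recovery mark during $[j,j+1]$. Let $|i'-i|\le1$. Each unselected particle in $U_{i'}$ then has, independently, probability at least $c>0$ of moving less than $r/2$, receiving a transmission from that particle, having no recovery mark and ending in $U_{i'}$.

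So condition (b) of Lemma 12 holds for large $N$, at every density. Condition (a) then holds with $\Lambda=\eta$ for large $\eta$. If all particles in $U_0$ are initially infected, the origin is occupied with probability close to $1$. The infection therefore survives with positive probability, and $\eta_c<\infty$.

**Upper semicontinuity.** Let $\mu<\infty$ and $\eta_c<\eta<\bar\eta$. Step 1 of Section 4.4 used supercriticality only through the move probabilities in Lemma 9 at one large $L$. The required size of $L$ is locally uniform in the finite rates. Each move depends on almost surely finitely many particles over a bounded time, so its probability is continuous in these rates. Hence survival at density $\eta$ persists for nearby rates.

If $\eta_c=\eta_B$ in the instantaneous model, upper semicontinuity follows from the general bound $\eta_c\le\eta_B$. At $\mu=\infty$, it follows from monotonicity in $\mu$.

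**Lower semicontinuity.** Let $\eta<\eta_c$ and let $\alpha$ be small. Choose $T\ge\alpha^{-\beta}$ with $\theta_T(\eta)<\alpha^\beta$. If $\theta_T(\eta)$ is continuous in the rates, then (3.1) gives $\eta_c\ge\eta-K_1\alpha$ for all nearby rates.

At finite values of the rates, including $\lambda=0$, this continuity follows from Lemma 1, which reduces $A_T$ to finitely many particles. At $\lambda=0$ we have $\theta_T(\eta)\le2^d\eta e^{-\mu T}$ for every $\eta$. So the same argument proves that $\eta_c\to\infty$ as $\lambda\downarrow0$.

It remains to prove continuity of $\theta_T$ at $\mu=\infty$ in the instantaneous model. Again only finitely many particles matter. Couple the recovery marks so that they increase with $\mu$.

Almost surely, two different pairs are never simultaneously at distance exactly $2r$, because Brownian motion does not hit a smooth submanifold of codimension two. So $[0,T]$ splits into finitely many intervals in each of which at most one pair $\{u,u'\}$ changes its contact status. We can arrange that no pair is at distance $2r$ at an endpoint, and that no contact changes in the first interval.

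We claim that, for large $\mu$, the infected set at each right endpoint agrees with that for $\mu=\infty$, and is a union of clusters of size at least two. This is clear for the first interval. For a later interval there are three cases.

* If $u$ and $u'$ both have another neighbour, no infected particle is ever isolated, and $\mu$ plays no role.
* If only $u'$ has another neighbour, its state does not change. For large $\mu$, the particle $u$ ends infected exactly when it ends in contact with an infected $u'$.
* If neither has another neighbour, then either they stay in contact and nothing changes, or they are apart on an open interval and both end healthy for large $\mu$.

The claim follows by induction. Thus $1_{A_T}$ converges almost surely as $\mu\to\infty$, which completes the proof. ∎
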